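\documentclass{article}
\usepackage{amsmath,amssymb}

\newenvironment{proof}{\noindent{\bf Proof}:}{\hfill$\square$\vskip 4mm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}\,}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pp}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Effective motives and $p$-adic integration in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the $p$-adic integration of Coleman, Colmez and Vologodsky from $1$-forms to forms of any degree, on varieties with arbitrary reduction. To every smooth variety over $\overline{\Q}_p$ we attach functorially a Zariski sheaf of algebras of locally analytic functions. It contains Vologodsky's iterated integrals and satisfies the identity principle, and its de Rham complex is a resolution of the constant sheaf.

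As an application, we define the $p$-adic integral of an algebraic $n$-form over an $n$-chain with boundary on a subvariety. This gives, for every prime $p$, a ring homomorphism from the algebra of effective formal periods of Kontsevich and Zagier to $\overline{\Q}_p$.

The results are unconditional. The Monodromy Conjecture is open in degrees above $2$, but we show that integration needs it only in the extreme weights, where it holds.
\end{abstract}

\tableofcontents

\section{Introduction}

\pp{1.1. Notation.} Let $p$ be a prime and $k=\overline{\Q}_p$. Varieties are over $k$ unless another field is named. We fix a branch of the $p$-adic logarithm with $\log p\in\Q_p$. To speak of singular cohomology, we also fix an isomorphism of fields $k\simeq\C$.

\pp{1.2.} Vologodsky [V] proved that a unipotent connection on a smooth variety $X$ has a canonical parallel translation, whatever the reduction of $X$. Its matrix coefficients are the {\it iterated integrals}. They form a ring of locally analytic functions on $X(k)$ in which every closed $1$-form has a primitive, unique up to a constant.

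This ring is too small for forms of higher degree. A non-zero regular $2$-form on a K3 surface has no primitive with such coefficients on any non-empty Zariski open set (Proposition \ref{small}). Our first result supplies the missing functions.

\pp{1.3.} Let $X$ be smooth. A function $X(k)\to k$ is {\it locally analytic} if it is given by a convergent power series on a small polydisc around each point. Such functions form a sheaf of $\cO_X$-algebras in the Zariski topology.

\pp{1.4. Theorem A.} {\it For every smooth variety $X$ there is a canonical sheaf $\cP_X$ of $\cO_X$-algebras of locally analytic functions, with the following properties.

a) The sheaves $\cP_X$ are preserved by pullback along arbitrary morphisms, by vector fields, and by conjugation under $Gal(k/\Q_p)$.

b) (Identity principle.) If $X$ is connected and the Taylor series of $f\in\cP_X(X)$ vanishes at one point, then $f=0$.

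c) (Poincar\'e lemma.) The sequence of Zariski sheaves
$$0\longrightarrow k\longrightarrow\cP_X\stackrel{d}{\longrightarrow}\cP_X\otimes_{\cO_X}\Omega^1_X\stackrel{d}{\longrightarrow}\cP_X\otimes_{\cO_X}\Omega^2_X\longrightarrow\cdots$$
is exact.

d) If $E$ is a unipotent connection on a connected $X$, then $E\otimes\cP_X$ has a basis of global parallel sections. The resulting isomorphisms $E_x\simeq E_y$ are Vologodsky's parallel translation.}

\medskip
We call sections of $\cP_X$ {\it period functions}. Part c) also has a relative form (Theorem \ref{poincare}).

For connected $X$, part c) gives a functorial multiplicative augmentation $R\Gamma(X,\Omega^\bullet_X)\to R\Gamma_{Zar}(X,k)=k$. Thus the canonical base point which [V] provides for the unipotent fundamental group exists for the whole de Rham homotopy type.

\pp{1.5.} To state the second result, let $X$ be any variety, possibly singular, and let $Y\subset X$ be a closed subvariety. We write $W_\bullet$ for Deligne's weight filtration.

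\pp{1.6. Theorem B.} {\it For every $n$ there is a canonical pairing
$$H_n(X(\C),Y(\C);\Q)\times H^n_{DR}(X,Y)\longrightarrow k,\qquad(\sigma,\omega)\mapsto\int^{(p)}_\sigma\omega,$$
which is $\Q$-linear in $\sigma$, $k$-linear in $\omega$, and has the following properties.

1) (Change of variables and Stokes formula.) It is compatible with morphisms of pairs and with the boundary maps of triples.

2) (Fubini formula.) $\int^{(p)}_{\sigma\times\sigma'}\omega\boxtimes\omega'=\int^{(p)}_\sigma\omega\cdot\int^{(p)}_{\sigma'}\omega'$.

3) The functional $\int^{(p)}_\sigma$ is zero if and only if $\sigma$ annihilates $W_0H^n(X(\C),Y(\C);\Q)$.

4) For $n=0$ it is evaluation at points. If $X$ is smooth, $\sigma$ is a path from $x$ to $y$, and $\omega$ is a closed $1$-form, it is Colmez's integral $\int_x^y\omega$.

5) Let $(\cX,\cY)\to S$ be a family of pairs over a smooth variety. After replacing $S$ by a non-empty variety \'etale over it, the following holds. For every section $\omega$ of the Gauss--Manin bundle $\cH^n_{DR}(\cX,\cY/S)$ and every flat (multivalued) family of chains $\sigma_s$, the integral $\int^{(p)}_{\sigma_s}\omega_s$ is a period function of $s$, and
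$$d\int^{(p)}_{\sigma_s}\omega_s=\int^{(p)}_{\sigma_s}\nabla\omega_s .$$}

\pp{1.7.} The algebra of effective formal periods ([KZ], [HM]) is spanned by symbols $(X,Y,\omega,\sigma)$ defined over $\overline\Q$. Its relations are bilinearity and the rules in 1), and its product is given by 2). So we obtain:

\pp{Corollary.} {\it Embeddings of $\overline\Q$ into $\C$ and into $\overline\Q_p$ determine a homomorphism of $\overline\Q$-algebras from the algebra of effective formal periods to $\overline\Q_p$. It sends $2\pi i$ to $0$, logarithms to $p$-adic logarithms, and abelian integrals to Colmez's integrals.}

\medskip
In other words, an identity between integrals that follows from the rules of Kontsevich and Zagier remains true $p$-adically, at good and bad primes alike.

\pp{1.8. Example.} The integral is computed by taking primitives repeatedly. Let $C_1,\dots,C_m$ be smooth curves forming a polygon on a smooth surface, with $C_j$ joining the vertex $x_{j-1}$ to the vertex $x_j$, and $x_m=x_0$. Suppose that a $2$-form $\omega$ has a primitive $\eta$ with coefficients in $\cP$ on the whole surface. Choose period functions $f_j$ on $C_j$ with $df_j=\eta|_{C_j}$. If $\partial\sigma$ runs once around the polygon, then
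$$\int^{(p)}_\sigma\omega=\sum_j\bigl(f_j(x_j)-f_j(x_{j-1})\bigr).$$

\pp{1.9.} Here is the idea of the construction. The de Rham realization $M_{DR}$ of a mixed motive over $k$ carries the weight filtration $W_\bullet$, a decomposition $M_{DR}=\bigoplus_iM^i_{DR}$ by the weights of the Frobenius, and a monodromy operator $N:M^i_{DR}\to M^{i-2}_{DR}$. The Monodromy Conjecture ([V], 7.4) says how the three are related, and it would give a canonical splitting of $W_\bullet$. For the fundamental group the conjecture reduces to $H^1$ and $H^2$, where it is known. Forms of higher degree lead to motives for which it is open.

We observe that integration does not require the whole splitting. It suffices to project onto $W_0$, and to do so only for {\it effective} motives, that is, for those built from the cohomology of varieties without inverting the Lefschetz motive.

\pp{Theorem C.} {\it Let $M$ be an effective motive over $k$. Then
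\begin{equation}\label{split}
M_{DR}=W_0\ \oplus\ \bigoplus_{a>0}N^aW_a\ \oplus\ \bigoplus_{i>0}M^i_{DR}.
\end{equation}
The projection $r_M:M_{DR}\to W_0$ is functorial, and $r_{M\otimes M'}=r_M\otimes r_{M'}$.}

\pp{1.10.} Period functions are the matrix coefficients of $r$ in families of effective motives. The proof of Theorem A then has two steps.

First, on a small Zariski open set every cohomology class of positive degree is killed by an embedding of the coefficients into a larger {\it effective} family (Section 3).

Second, we must control the relations between period functions, since a form with coefficients in $\cP$ need not visibly come from a closed form with motivic coefficients. For this we collect all effective families into one algebra $\cA$. Every non-zero subobject of $\cA$ contains the unit. We deduce that the de Rham complex of $\cA$ is flat over the constants of $\cA$, and that all relations between period functions come from relations between constants (Section 6).

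\pp{1.11. Remark.} The Monodromy Conjecture itself is not proved here. For this reason we do not split the rest of the weight filtration, and we do not treat non-effective motives. Nor do we claim that the properties listed in Theorems A and B determine the theory uniquely.

\pp{1.12.} Integration of $1$-forms and iterated integration were developed by Coleman [Co], Zarhin [Za], Colmez [Colmez], Besser [Bes2], Vologodsky [V] and Berkovich [Ber]. The closest earlier work in higher degrees is Besser's finite polynomial cohomology [Bes1], extended to bad reduction in [BLZ]. There the integral of a form is a cohomology class, defined up to an indeterminacy, which one evaluates on algebraic cycles.

Several of our tools come from earlier work.
\begin{itemize}
\item When $N=0$, the map $r$ is the usual Frobenius projector. In general it is defined by the conditions that single out the canonical path in [V], 1.22. For modules satisfying the full Monodromy Conjecture, a splitting of this kind goes back to Deligne; see Betts and Litt [BL].
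\item The positivity argument in the extreme weights is the classical one, used for curves and surfaces in [RZ] and [Mo].
\item The method of killing cohomology is adapted from Beilinson [Bei] and Nori [No].
\item Over $\C$ there is a parallel theory, the single-valued integration of Brown and Dupont [BD]. Brown [Br] discusses $p$-adic periods at primes of good reduction, and uses the weight zero part of an effective motive to pass from chains to de Rham periods.
\end{itemize}

Section 2 lists the known results on which the proofs rest.

\section{Motivic local systems}

\pp{2.1. The categories.} Ivorra and Morel [IM] attach to a quasi-projective variety in characteristic $0$ a derived category of Nori motives. These categories have the six operations and a constructible $t$-structure. They also have a conservative $t$-exact realization in $\Q_p$-sheaves which commutes with the operations ([IM], [Te], [Tu]). We write $R^if_*$ for cohomology in this $t$-structure. Exactness, base change and the vanishing of a morphism in the heart can be checked on realizations.

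Let $X$ be a smooth connected quasi-projective variety. For each model of $X$ over a finite extension of $\Q_p$, take the objects of the heart whose realization is a local system. We denote by $\cM(X)$ the direct limit of these categories, and write $\cM(k)$ when $X$ is a point. Disconnected varieties are treated component by component. We use two facts.

\medskip
(M1) $\cM(X)$ is a Tannakian category over $\Q$. Its unit is denoted by $\one$.

(M2) ([IM], Section 6.) Each object has a finite weight filtration $W_\bullet$, compatible with tensor products and pullbacks. The functors $W_a$ are exact. Pure objects are semisimple. If $g$ is smooth and projective, then $R^wg_*\one$ is pure of weight $w$.

\medskip
For $M\in\cM(X)$ we have the cohomology $H^i(X,M)\in\cM(k)$. The pullback of $C\in\cM(k)$ to $X$ is denoted by $\underline C$ and is called constant. The functor $C\mapsto\underline C$ is fully faithful, and $\underline{H^0(X,M)}$ is the largest constant subobject of $M$.

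\pp{2.2. The de Rham realization.} The $p$-adic realization of a Nori motive over a $p$-adic field is potentially semi-stable ([DN], Section 4). By [LZ], Theorem 3.9, the realization of any $M\in\cM(X)$ is therefore a de Rham local system. We define $M_{DR}$ by applying to it the $p$-adic Riemann--Hilbert functor of [DLLZ] and extending scalars to $k$.

\medskip
(D1) ([Sch], [LZ], [DLLZ].) $M\mapsto M_{DR}$ is an exact tensor functor to vector bundles on $X$ with a regular integrable connection. It commutes with pullbacks. On a point it is Fontaine's functor $D_{dR}$. If $g$ is smooth and projective, $(R^wg_*\one)_{DR}$ is the Gauss--Manin connection, which is semisimple by [De2], 4.2.6.

(D2) ([DLLZ], Theorem 1.1.) There is an isomorphism $H^i(X,M)_{DR}\simeq H^i_{DR}(X,M_{DR})$. It is functorial in $M$ and compatible with tensoring $M$ by a constant object.

\pp{2.3. Frobenius and monodromy.} Let $M\in\cM(k)$. Choose a finite extension $K$ of $\Q_p$ over which $M$ is defined and semi-stable, and let $q=p^c$ be the order of its residue field. Our branch of the logarithm identifies $M_{DR}$ with the scalar extension of the $(\phi,N)$-module $D_{st}(M)$. So $\phi^c$ and $N$ act $k$-linearly on $M_{DR}$.

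Let $M^i_{DR}$ be the sum of the generalized eigenspaces of $\phi^c$ whose eigenvalues are $q$-Weil numbers of weight $i$. Then $NM^i_{DR}\subset M^{i-2}_{DR}$. These subspaces do not depend on $K$. Neither does $N$, up to a normalizing factor which plays no role below. Both structures are functorial and compatible with tensor products.

\medskip
(D3) (Shimizu [Sh]; see also [BS], Section 3.) Let $M\in\cM(X)$ and $x\in X(k)$. After a finite extension of the base field, the realization of $M$ is horizontal semi-stable on a neighborhood of $x$. Consequently, for all $y$ in a small polydisc around $x$, the analytic parallel translation $M_{DR,x}\simeq M_{DR,y}$ comes from an isomorphism of $(\phi,N)$-modules.

\pp{2.4. Towers.} We call a morphism $\pi:X\to S$ of smooth connected quasi-projective varieties {\it elementary} if it has the following two properties.

i) $X=\overline X-D$, where $\overline X\to S$ is a smooth projective family of connected curves, and $D$ is closed in $\overline X$ and finite, \'etale and surjective over $S$.

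ii) There is a closed subvariety $Z\subset X$ which is finite, \'etale and surjective over $S$.

A {\it tower} is a composition of elementary morphisms. It is an affine morphism with connected fibers. A variety is called {\it small} if it is a tower over a point.

Let $f:X\to S$ be a tower. The functors $R^if_*$ preserve local systems and commute with base change. The relative de Rham cohomology sheaves of a regular connection on $X$ are vector bundles on $S$, and they also commute with base change ([De1], [AB]).

\begin{lemma}\label{artin}
Over an algebraically closed field of characteristic $0$, each closed point of a smooth variety has a basis of small Zariski neighborhoods.
\end{lemma}
\begin{proof}
Let $x$ be the point, and assume that the dimension is positive. By [Ar], any neighborhood of $x$ contains a neighborhood $X$ with a morphism $\pi$ satisfying i). Choose a hypersurface section of $\overline X$ which meets the fiber through $x$ transversally and away from $D$. It satisfies ii) over a neighborhood of $\pi(x)$. By induction on the dimension, we may take that neighborhood to be small.
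\end{proof}

\section{Effective motives}

\pp{3.1. Definition.} An object $M\in\cM(X)$ is {\it generically effective} if, on some dense open $U\subset X$, it has a finite filtration whose quotients are direct summands of objects $R^wg_*\one$, with $g:Y\to U$ smooth and projective. It is {\it effective} if its pullback along every morphism $T\to X$, with $T$ smooth, connected and quasi-projective, is generically effective.

We denote by $\cE(X)\subset\cM(X)$ the full subcategory of effective objects. Their weights are non-negative. Hence $W_0(M\otimes M')=W_0M\otimes W_0M'$ on $\cE(X)$.

\begin{lemma}\label{stable}
a) Effectivity is preserved by subquotients, extensions, tensor products and pullbacks.

b) If $h:Y\to S$ is smooth and quasi-projective, then $R^mh_*\one$ is generically effective on a dense open subset of $S$.

c) If $\pi:X\to S$ is finite \'etale or elementary, then $R^i\pi_*$ maps $\cE(X)$ to $\cE(S)$.
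\end{lemma}
\begin{proof}
a) For subquotients we use the semisimplicity of $R^wg_*\one$, and for tensor products the K\"unneth formula. The other two cases follow from the definition.

b) After shrinking $S$, we can write $Y$ as the complement of a relative simple normal crossings divisor in a smooth projective $S$-scheme. Let $g_I:D_I\to S$ be the intersections of its components, including the one for $I=\emptyset$. By the Gysin sequences, $R^mh_*\one$ is an iterated extension of subquotients of the objects $R^bg_{I*}\one(-|I|)$. Such an object is a direct summand of the cohomology of $D_I\times\mathbb{P}^{|I|}$ over $S$.

c) By base change it suffices to show that $R^i\pi_*M$ is generically effective. So we may shrink $S$. The finite \'etale case follows from $\pi_*R^wg_*\one=R^w(\pi g)_*\one$.

Let $\pi$ be elementary, so that only $i=0,1$ occur. Let $j:U\to X$ be a dense open subset on which $M$ has a filtration as in 3.1. The restriction from a smooth curve to a dense open subset is injective on $H^0$ and $H^1$ of a local system. So, after shrinking $S$, the object $R^i\pi_*M$ embeds into $R^i(\pi j)_*j^*M$. By the long exact sequences it is enough to treat $R^i(\pi j)_*R^wg_*\one$. The Leray spectral sequence of the smooth projective morphism $g$ degenerates, by Deligne's theorem. Hence this object is a subquotient of $R^{i+w}(\pi jg)_*\one$, and b) applies.
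\end{proof}

\pp{3.2. Killing cohomology.} The next result is the reason why effective motives are enough for the Poincar\'e lemma.

\begin{proposition}\label{kill}
Let $f:X\to S$ be a tower and $M\in\cE(X)$. There is a monomorphism $M\to M'$ in $\cE(X)$ such that the maps $H^i(X_s,M)\to H^i(X_s,M')$ are zero for all $i>0$ and all $s\in S(k)$.
\end{proposition}
\begin{proof}
We use induction on the relative dimension. If it is $0$, take $M'=M$. Otherwise write $f=f'\pi$, where $\pi:X\to T$ is elementary and $f'$ is a tower. Let $Z\subset X$ be as in 2.4, and let $M_Z\in\cE(T)$ be the direct image of $M|_Z$.

Adjunction and restriction to $Z$ define a morphism
$$u:\ \pi^*R\pi_*M\longrightarrow M\oplus\pi^*M_Z .$$
Both components of $u$ are injective on $\pi^*R^0\pi_*M$, because the fibers of $\pi$ are connected and meet $Z$. Also $R^i\pi_*M=0$ for $i>1$. So the cone $M_1$ of $u$ is concentrated in degree $0$, and there is an exact sequence
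$$0\to\pi^*R^0\pi_*M\to M\oplus\pi^*M_Z\xrightarrow{(\alpha,\beta)}M_1\to\pi^*R^1\pi_*M\to0 .$$
By Lemma \ref{stable}, $M_1$ is effective. The map $\alpha$ is injective, since the second component of the first arrow is.

Let $c\in H^i(X_s,M)=H^i(T_s,R\pi_*M)$ be a class in the realization. Its pullback to $H^i(X_s,\pi^*R\pi_*M)$ is sent by $u$ to $(c,\pi^*c_Z)$, where $c_Z\in H^i(T_s,M_Z)$ is the restriction of $c$. Therefore
\begin{equation}\label{move}
\alpha(c)=-\beta(\pi^*c_Z).
\end{equation}
By induction there is a monomorphism $M_Z\to L$ in $\cE(T)$ which kills $H^i(T_s,M_Z)$ for all $i>0$ and all $s$. Let $M'$ be the pushout of $\beta$ and $\pi^*M_Z\to\pi^*L$. It is effective, and $M\to M_1\to M'$ is injective. The map $\pi^*M_Z\to M'$ factors through $\pi^*L$. By (\ref{move}), the class $c$ dies in $M'$ when $i>0$.
\end{proof}

\section{The Monodromy Conjecture in the extreme weights}

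\pp{4.1.} We begin with pure motives.

\begin{proposition}\label{corner}
Let $M\in\cE(k)$ be pure of weight $w$. Then $M_{DR}=\bigoplus_{i=0}^{2w}M^i_{DR}$, and
$$N^w:\ M^{2w}_{DR}\longrightarrow M^0_{DR}$$
is an isomorphism.
\end{proposition}
\begin{proof}
The assertion passes to direct sums and direct summands. So we may take $M=H^w(Y)$, with $Y$ smooth, projective and connected, and we may assume $w>0$.

An injection of pure motives splits by (M2). We may therefore replace $Y$ by any smooth projective variety mapping to $Y$, as long as the pullback on $H^w$ is injective. A linear section of $Y\times\mathbb{P}^w$ and the Weak Lefschetz Theorem reduce us to $\dim Y=w$. By de Jong's theorem [dJ], we may then assume that $Y$ has a projective strictly semi-stable model over a finite extension $K$ of $\Q_p$.

Let $Y^{(a)}$ be the disjoint union of the $(a+1)$-fold intersections of components of the special fiber. After an unramified extension, all components of all $Y^{(a)}$ are geometrically connected. By [Ts], $D_{st}(M)$ is the Hyodo--Kato cohomology. It is computed by the weight spectral sequence ([Mo], [Na]):
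$$E_1^{-a,m+a}=\bigoplus_{j\geq\max(0,-a)}H^{m-a-2j}_{cris}(Y^{(a+2j)})(-a-j)\ \Longrightarrow\ D_{st}(H^m(Y)).$$
The term $E_1^{-a,m+a}$ is pure of weight $m+a$ by [KM]. So the sequence degenerates at $E_2$, and the weights on $H^w$ lie between $0$ and $2w$.

The row of weight $0$ is the complex $H^0(Y^{(\bullet)})$. It is a scalar extension of the cochain complex $(C^\bullet,\delta)$, with coefficients in $\Q$, of the dual complex of the special fiber. The row of weight $2w$ consists of the top cohomology groups of the $Y^{(a)}$, with Gysin maps. It is the transposed complex. Up to a non-zero factor, $N^w$ is induced by the identity of $H^0(Y^{(w)})$. So the map in the proposition is, up to that factor, a scalar extension of
$$\ker\bigl(\delta^t:C^w\to C^{w-1}\bigr)\longrightarrow C^w/\delta C^{w-1}.$$
The left side is the orthogonal complement of $\delta C^{w-1}$ for the standard inner product on $C^w$. This inner product is positive definite over $\Q$, so the map is bijective.
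\end{proof}

\pp{4.2. Proof of Theorem C.} Write $V=M_{DR}$, with filtration $W_a$ and grading $V^i$. The objects $\gr^W_aM$ are effective and pure. By Proposition \ref{corner}, $W_a$ is the sum of the spaces $W_a\cap V^i$ with $0\leq i\leq 2a$. In particular
\begin{equation}\label{nilp}
N^{a+1}W_a=0 .
\end{equation}

The restriction of $N^a$ to $W_a$ kills $W_{a-1}$ and all the $W_a\cap V^i$ with $i<2a$. So it factors through a map $(\gr^W_aV)^{2a}\to W_a\cap V^0$. The composition of this map with the projection to $(\gr^W_aV)^0$ is bijective, again by Proposition \ref{corner}. Hence
$$W_a\cap V^0=(W_{a-1}\cap V^0)\oplus N^aW_a .$$
Induction on $a$ gives (\ref{split}). Morphisms respect each summand of (\ref{split}), so $r$ is functorial.

Now let $V'=M'_{DR}$. The operator $r_M\otimes r_{M'}$ is the identity on $W_0\otimes W'_0$. It kills $(V\otimes V')^i$ for $i>0$, because all Frobenius weights are non-negative. The space $W_a(V\otimes V')$ is spanned by the vectors $v\otimes v'$ with $v\in W_b$, $v'\in W'_c$ and $b+c=a$. By (\ref{nilp}),
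$$N^a(v\otimes v')=\binom{a}{b}\,N^bv\otimes N^cv' .$$
If $a>0$, then $b>0$ or $c>0$, so $r_M\otimes r_{M'}$ kills this vector. Thus $r_M\otimes r_{M'}=r_{M\otimes M'}$. \hfill$\square$

\section{Construction of the sheaf $\cP_X$}

\pp{5.1.} Let $M\in\cE(X)$, and let $\gamma:W_0M\to\one$ be a morphism. To a section $m$ of $M_{DR}$ we attach the function
$$\rho_\gamma(m):X(k)\to k,\qquad x\mapsto\gamma\bigl(r_{M_x}(m(x))\bigr).$$
The map $\rho_\gamma$ is $\cO_X$-linear.

\begin{lemma}\label{analytic}
The function $\rho_\gamma(m)$ is locally analytic, and $d\rho_\gamma(m)=\rho_\gamma(\nabla m)$.
\end{lemma}
\begin{proof}
Take a polydisc as in (D3), and a basis $e_j$ of parallel sections on it. Parallel translation preserves $N$ and the Frobenius weights. It also preserves $W_\bullet$, which is a filtration by subconnections. So it commutes with $r$. Since $\gamma$ is parallel, the values $c_j=\gamma(r(e_j(y)))$ do not depend on the point $y$ of the polydisc. If $m=\sum h_je_j$, then $\rho_\gamma(m)=\sum c_jh_j$, and both assertions follow.
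\end{proof}

\pp{5.2.} For $X$ smooth, connected and affine, let $P(X)$ be the set of all functions $\rho_\gamma(m)$, where $M\in\cE(X)$, $\gamma:W_0M\to\one$ and $m\in\Gamma(X,M_{DR})$. Taking direct sums shows that $P(X)$ is an $\cO(X)$-module. It contains $\cO(X)$, and by Theorem C
$$\rho_\gamma(m)\,\rho_{\gamma'}(m')=\rho_{\gamma\otimes\gamma'}(m\otimes m').$$
So $P(X)$ is an $\cO(X)$-algebra.

For any smooth $X$ we define $\cP_X$ to be the sheaf of functions which, locally in the Zariski topology, belong to the algebras $P(U)$.

\pp{5.3. Proof of Theorem A, a).} Stability under vector fields is Lemma \ref{analytic}. Stability under pullbacks follows from Lemma \ref{stable} and (D1), since $r$ is defined fiber by fiber. An element of $Gal(k/\Q_p)$ identifies a model of $X$ with a model of the conjugate variety, as schemes over $\Q_p$. It commutes with our branch of the logarithm and preserves the weights of Weil numbers. So it transports the whole construction. \hfill$\square$

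\section{The universal algebra and the identity principle}

In this section $X$ is smooth, connected and affine. We identify quasi-coherent sheaves on $X$ with their modules of global sections, and we extend the functors of Section 2 to ind-objects.

\pp{6.1.} The functor $M\mapsto\Hom(W_0M,\one)$ on $\cE(X)$ is left exact. Hence it is represented by an object $\cA$ of $\Ind\cE(X)$:
\begin{equation}\label{univ}
\Hom(M,\cA)=\Hom(W_0M,\one).
\end{equation}
Objects of $\cE(X)$ have finite length, so $\cA$ is the union of its subobjects lying in $\cE(X)$.

\begin{lemma}\label{socle}
We have $W_0\cA=\one$. The object $\cA$ is a commutative algebra with unit $W_0\cA$. Every non-zero subobject of $\cA$ in $\Ind\cM(X)$ contains $\one$.
\end{lemma}
\begin{proof}
The first assertion is (\ref{univ}) applied to objects of weight $0$. The multiplication is the morphism $\cA\otimes\cA\to\cA$ which corresponds to $W_0(\cA\otimes\cA)=\one$. The axioms hold because a morphism from an effective object to $\cA$ is determined by its restriction to $W_0$.

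A subobject $M$ of $\cA$ is ind-effective by Lemma \ref{stable}. If $M\neq0$, then $W_0M\neq0$ by (\ref{univ}). Since $\one$ is simple, $W_0M=\one$.
\end{proof}

By the functoriality of $r$, the maps $\rho_\gamma$ assemble into a surjective homomorphism of algebras $\rho:\cA_{DR}\to P(X)$, compatible with the connections.

Put $A=H^0(X,\cA)$. This is an algebra in $\Ind\cM(k)$, and $\underline A\subset\cA$. By (D2), $A_{DR}$ is the algebra of parallel sections of $\cA_{DR}$. All fibers of $\underline A$ are equal to $A$, so $\rho$ takes $A_{DR}$ to constant functions. We get a homomorphism $A_{DR}\to k$, and we put
$$B=\cA_{DR}\otimes_{A_{DR}}k .$$
Then $\rho$ factors through a surjection $B\to P(X)$. Our aim is to show that it is an isomorphism.

\pp{6.2. Flatness.}

\begin{lemma}\label{flat}
Let $\mathcal T$ be a Tannakian category over $\Q$, and let $\Lambda$ be a non-zero commutative algebra in $\Ind\mathcal T$ whose only ideals are $0$ and $\Lambda$. Let $\omega$ be an exact tensor functor from $\mathcal T$ to finite projective modules over a commutative ring. Then, for every $\Lambda$-module $E$ in $\Ind\mathcal T$, the $\omega(\Lambda)$-module $\omega(E)$ is flat.
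\end{lemma}
\begin{proof}
The module $E$ is a filtered colimit of cokernels of maps $u:\Lambda\otimes V\to\Lambda\otimes V'$ with $V,V'\in\mathcal T$. So we may assume that $E$ is such a cokernel. The ideal of $j\times j$ minors of $\omega(u)$ is obtained by applying $\omega$ to the image of the map
$$\textstyle\Lambda\otimes\bigwedge^jV\otimes(\bigwedge^jV')^*\longrightarrow\Lambda$$
induced by $u$. This image is an ideal, hence it is $0$ or $\Lambda$. So every Fitting ideal of $\omega(E)$ is zero or the unit ideal, and $\omega(E)$ is projective.
\end{proof}

\begin{lemma}\label{change}
Let $F\in\cM(X)$. Then $(F\otimes\cA)_{DR}$ is flat over $A_{DR}$, and
$$H^i_{DR}(X,F_{DR}\otimes B)=H^i(X,F\otimes\cA)_{DR}\otimes_{A_{DR}}k .$$
\end{lemma}
\begin{proof}
By Lemma \ref{socle}, the algebras $A$ and $\underline A$ have no non-trivial ideals. We apply Lemma \ref{flat} twice.

Applied to the $\underline A$-module $F\otimes\cA$, it shows that $(F\otimes\cA)_{DR}$ is flat over $\cO(X)\otimes_kA_{DR}$, and hence over $A_{DR}$. So the de Rham complex of $(F\otimes\cA)_{DR}$ is a bounded complex of flat $A_{DR}$-modules.

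Applied to the $A$-modules $H^i(X,F\otimes\cA)$, together with (D2), it shows that the cohomology modules of this complex are flat too. The cohomology of such a complex commutes with every base change.
\end{proof}

\pp{6.3.} We can now determine the relations between period functions.

\begin{proposition}\label{relations}
Every non-zero submodule of $B$ stable under the connection contains $1$. Consequently $B\simeq P(X)$, and the Taylor expansion at any point is injective on $P(X)$.
\end{proposition}
\begin{proof}
The module $B$ is the union of the images of the connections $M_{DR}$, for $M\subset\cA$ of finite length. So the given submodule contains a simple connection $E$, which is a subquotient of $F_{DR}$ for some simple $F\in\cE(X)$.

On a dense open subset, the pure object $F$ is a direct sum of summands of objects $R^wg_*\one$. By (D1), $F_{DR}$ is semisimple there, and hence on $X$. So there is a parallel map $F_{DR}\to B$ with image $E$.

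By Lemma \ref{change}, applied to $F^*$, we get $H^0(X,F^*\otimes\cA)\neq0$. Thus there are $C\in\cM(k)$ and a non-zero morphism $F\otimes\underline C\to\cA$. Its image contains $\one$, by Lemma \ref{socle}. So the trivial connection is a subquotient of a sum of copies of $F_{DR}$. By semisimplicity, $F_{DR}$ has a non-zero parallel section. By (D2), $H^0(X,F)\neq0$. As $F$ is simple, it is constant.

It follows that $E$ is generated by a parallel element of $B$. By Lemma \ref{change} for $F=\one$, the parallel elements of $B$ form the line $A_{DR}\otimes_{A_{DR}}k=k\cdot1$. This proves the first assertion.

Finally, let $x\in X(k)$. The kernel of the composition $B\to P(X)\to\widehat\cO_{X,x}$ is stable under the connection and does not contain $1$. So it is zero.
\end{proof}

\pp{6.4. Proof of Theorem A, b).} By Proposition \ref{relations}, $f$ vanishes on a Zariski neighborhood of the given point. This neighborhood is dense in $X(k)$ for the $p$-adic topology, and $f$ is continuous. \hfill$\square$

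\section{The Poincar\'e lemma}

\pp{7.1.} We prove a relative statement, which is also needed for families of integrals.

\begin{theorem}\label{poincare}
Let $f:X\to S$ be a tower, with $S$ affine. Then the sequence
$$0\to P(S)\stackrel{f^*}{\longrightarrow}P(X)\to P(X)\otimes_{\cO(X)}\Omega^1_{X/S}\to P(X)\otimes_{\cO(X)}\Omega^2_{X/S}\to\cdots$$
is exact.
\end{theorem}
\begin{proof}
Let $\cA$ be the universal algebra of $X$, and put $K^\bullet=\cA_{DR}\otimes\Omega^\bullet_{X/S}$. We first show that $H^i(K^\bullet)=0$ for $i>0$.

A class in this group comes from the relative de Rham cohomology $\cH^i(X/S,M_{DR})$ of some $M\subset\cA$ of finite length. Choose $M\to M'$ as in Proposition \ref{kill}. By 2.4,
$$\cH^i(X/S,M_{DR})\longrightarrow\cH^i(X/S,M'_{DR})$$
is a map of vector bundles on $S$ whose formation commutes with base change. By (D2), applied to the varieties $X_s$, it vanishes on every fiber. So it is zero.

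The injection $W_0M\to W_0M'$ splits, by (M2). By (\ref{univ}), the inclusion $M\to\cA$ therefore extends to $M'$. Hence our class is zero.

So we have a bounded exact sequence $0\to H^0(K^\bullet)\to K^0\to K^1\to\cdots$. The $K^i$ are flat over $A_{DR}$, by Lemma \ref{change}. Hence the sequence stays exact after tensoring with $k$ over $A_{DR}$. By Proposition \ref{relations},
$$K^\bullet\otimes_{A_{DR}}k=P(X)\otimes\Omega^\bullet_{X/S}.$$
This complex is therefore exact in positive degrees, and its $H^0$ is $\rho(H^0(K^\bullet))$.

It remains to identify this last space. For $M\subset\cA$ of finite length put $L=R^0f_*M$. It is effective by Lemma \ref{stable}. The inclusion $f^*L\subset M$ gives a map $L_{DR}\to\cH^0(X/S,M_{DR})$. By (D2) it is bijective on fibers, so it is an isomorphism. Since $f$ has connected fibers, the morphism $W_0(f^*L)\to\one$ is the pullback of a morphism $W_0L\to\one$. Thus $\rho(H^0(K^\bullet))\subset f^*P(S)$.

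Conversely, the relative differential kills $f^*P(S)$. Finally, $f^*$ is injective because $f$ is surjective.
\end{proof}

\pp{7.2. Proof of Theorem A, c).} It suffices to check exactness at closed points. By Lemma \ref{artin}, the stalk of $\cP_X\otimes\Omega^\bullet_X$ at such a point is the direct limit of the complexes $P(U)\otimes\Omega^\bullet_U$ over its small neighborhoods $U$. Each of these is a resolution of $k$, by Theorem \ref{poincare} with $S$ a point. \hfill$\square$

\section{Comparison with iterated integrals}

\pp{8.1. The motive of paths.} Let $X$ be smooth, connected and quasi-projective, with structure map $a$, and fix $x\in X(k)$. We construct objects $U_n\in\cE(X)$ together with morphisms $\varepsilon_n:(U_n)_x\to\one$. They will satisfy $H^0(X,U_n)=\one$ and $W_0U_n=\one$, and $\varepsilon_n$ will be the identity on $W_0$.

Put $U_1=\one$. Given $U_n$, let $U_{n+1}$ be the cone of
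$$u:\ a^*\tau_{\leq1}Ra_*U_n\longrightarrow U_n\oplus\one .$$
The first component of $u$ is adjunction. The second is restriction to $x$ followed by $\varepsilon_n$. At the point $x$, the map $(\varepsilon_n,-1)$ composes to zero with $u$, so it extends to a morphism $\varepsilon_{n+1}$. As in the proof of Proposition \ref{kill}, we get an exact sequence
$$0\longrightarrow U_n\longrightarrow U_{n+1}\longrightarrow\underline{H^1(X,U_n)}\longrightarrow0,$$
and $H^1(X,U_n)$ dies in $U_{n+1}$. So the connecting map of this sequence is bijective, and $U_{n+1}$ is the universal extension of a constant object by $U_n$. By induction, the simple constituents of $U_{n+1}/\one$ are constant and occur in positive tensor powers of $H^1(X)$. This gives the required properties.

By (D2), the same description holds for the connections. So in both realizations, the pair $(U_n^*,\varepsilon_n)$ is the universal pointed unipotent object of level $n$. Its de Rham fiber at $y$ is the space of paths $\Pi^{DR}_n(x,y)$ of [V]. The resulting comparison between \'etale and de Rham paths is that of [Bet].

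\pp{8.2. Proof of Theorem A, d).} Vologodsky's canonical path is the unique element $v\in\Pi^{DR}_n(x,y)$ which lifts $1\in\Pi^{DR}_1(x,y)$ and satisfies
$$\phi v=v,\qquad N^bv\in W_{-b-1}\ \text{ for } b>0$$
([V], 1.22 and 9.7). As in [BL], we take the $(\phi,N)$-structure from the \'etale space of paths.

The projection $r:(U_n)_{DR,y}\to k$ is an element $v_y$ of $\Pi^{DR}_n(x,y)$ lifting $1$. All summands of (\ref{split}) come from $\phi$-stable subspaces of $D_{st}$, so $\phi v_y=v_y$. The functional $N^bv_y=\pm v_y\circ N^b$ kills $W_b$, so it lies in $W_{-b-1}$. Hence $v_y$ is the canonical path.

By Lemma \ref{analytic}, $y\mapsto v_y$ is a parallel section of $(U_n)^*_{DR}\otimes\cP_X$. Let $E$ be unipotent of level $n$. A vector $e\in E_x$ defines a parallel map $(U_n)^*_{DR}\to E$, and the image of our section is $y\mapsto v_y(e)$. As $e$ runs through a basis of $E_x$, we get the required basis. The general case follows by covering $X$ with affine open sets, since the canonical paths are functorial and compatible with composition. \hfill$\square$

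\pp{8.3.} Thus the iterated integrals on an affine variety $U$ are the elements of $\bigcup_n\rho((U_n)_{DR})$. We now justify the claim made in 1.2.

\begin{proposition}\label{small}
Let $X$ be a smooth connected projective surface with $H^1_{DR}(X)=0$, and let $\omega\neq0$ be a regular $2$-form on it. Let $U\subset X$ be a non-empty affine open set. Then $\omega$ is not the differential of a $1$-form on $U$ whose coefficients are iterated integrals.
\end{proposition}
\begin{proof}
The connection $(U_n)_{DR}$ on $U$ is unipotent, and its only parallel sections are the constants. So $\rho$ is injective on it. If the primitive existed, $\omega$ would therefore lie in the kernel $J$ of
$$H^2_{DR}(U)\longrightarrow H^2_{DR}(U,(U_n)_{DR})$$
for some $n$.

Over $\C$, the connection $(U_n)_{DR}$ underlies an admissible variation of mixed Hodge structure [HZ]. It is an iterated extension of constant variations occurring in tensor powers of $H^1(U)$, and $H^1(U)$ is of type $(1,1)$. The mixed Hodge structure $J$ is a quotient of $H^1(U,U_n/\one)$. So it is of Tate type, and $F^2J\cap W_2J=0$. But $\omega$ is a non-zero element of $F^2\cap W_2$ in $H^2(U)$ [De2].
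\end{proof}

\section{Proof of Theorem B}

\pp{9.1. Definition of the integral.} Smooth varieties form a base for the $h$-topology on varieties, and this topology is finer than the Zariski topology. By Theorem A, we get morphisms of $h$-sheaves of commutative differential graded algebras
$$\Omega^\bullet\longrightarrow\cP\otimes\Omega^\bullet\longleftarrow k,$$
of which the second is a quasi-isomorphism. The $h$-cohomology of a pair with coefficients in $\Omega^\bullet$ is its de Rham cohomology ([HM], 3.2). Singular cohomology satisfies $h$-descent, so it receives a natural multiplicative map from $H^*_h(-;k)$. We obtain
$$I:\ H^n_{DR}(X,Y)\longrightarrow H^n_h(X,Y;k)\longrightarrow H^n(X(\C),Y(\C);k),$$
and we put $\int^{(p)}_\sigma\omega=\langle\sigma,I(\omega)\rangle$.

By construction, $I$ commutes with pullbacks, boundary maps and products. This proves 1) and 2).

\pp{9.2. Computation by hypercoverings.} By resolution of singularities and Lemma \ref{artin}, there is a morphism $Y_\bullet\to X_\bullet$ of $h$-hypercoverings of $Y$ and $X$ whose terms are finite disjoint unions of small varieties. For a complex of presheaves $G$, write $G(X_\bullet,Y_\bullet)$ for the total complex of $G(X_\bullet)\to G(Y_\bullet)$.

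The terms are smooth and affine, so $\Omega^\bullet(X_\bullet,Y_\bullet)$ computes $H^*_{DR}(X,Y)$. By Theorem \ref{poincare}, the map $I$ is the composition of
\begin{equation}\label{zigzag}
H^n\bigl(\Omega^\bullet(X_\bullet,Y_\bullet)\bigr)\to H^n\bigl((P\otimes\Omega^\bullet)(X_\bullet,Y_\bullet)\bigr)\simeq H^n(\pi_0X_\bullet,\pi_0Y_\bullet;k)
\end{equation}
with the natural map $H^n(\pi_0X_\bullet,\pi_0Y_\bullet;k)\to H^n(X(\C),Y(\C);k)$.

The map (\ref{zigzag}) is surjective, since $\Omega^\bullet$ contains the constants. The second map is an isomorphism onto $W_0\otimes k$. Indeed, $W_0H^b$ of a smooth variety vanishes for $b>0$, so only the bottom row of the descent spectral sequence contributes to $W_0$. Hence the image of $I$ is $W_0\otimes k$. This proves 3).

If the pair is defined over $\overline\Q$, the hypercoverings can be chosen over $\overline\Q$. So the integral depends only on the two embeddings of $\overline\Q$, as claimed in 1.7.

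\pp{9.3. Low degrees.} For $n=0$ property 4) is clear. Let $\omega$ be a closed $1$-form on a smooth connected $X$. By Theorem A, d), Vologodsky's primitive $f$ of $\omega$ is a global section of $\cP_X$. In the relative complex of $(X,\{x,y\})$ with coefficients in $\cP\otimes\Omega^\bullet$, the form $\omega=df$ is cohomologous to the cocycle given by the values of $f$ at $x$ and $y$. So its integral over a path from $x$ to $y$ is $f(y)-f(x)$. This is Colmez's integral, by [V], 17.2, which proves 4).

In particular, the integral of $dt/t$ from $1$ to $a$ is the $p$-adic logarithm of $a$. Its integral around the origin is $0$, by 3).

\pp{9.4. Families.} We may assume that $S$ is connected. Choose hypercoverings as in 9.2 for the geometric generic fiber of $(\cX,\cY)$, and truncate them in degree $n+2$. After replacing $S$ by a connected affine variety \'etale over it, they spread out to truncated hypercoverings $\cY_\bullet\to\cX_\bullet$ whose terms are disjoint unions of towers over $S$.

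The group $\Lambda=H^n(\pi_0\cX_\bullet,\pi_0\cY_\bullet;\Q)$ is then identified with $W_0H^n$ of every fiber, by flat sections. So a flat family $\sigma_s$ defines a single functional $\lambda$ on $\Lambda$.

The Gauss--Manin bundle is $H^n$ of the complex $\Omega^\bullet_{/S}(\cX_\bullet,\cY_\bullet)$ of relative forms. Theorem \ref{poincare}, applied to each tower, gives an $\cO(S)$-linear map
$$I_S:\ \cH^n_{DR}(\cX,\cY/S)\longrightarrow H^n\bigl((P\otimes\Omega^\bullet_{/S})(\cX_\bullet,\cY_\bullet)\bigr)\simeq\Lambda\otimes_\Q P(S).$$
Period functions restrict to period functions on the fibers. Hence the value of $I_S(\omega)$ at $s$ is the image of $\omega_s$ under (\ref{zigzag}). So
$$\int^{(p)}_{\sigma_s}\omega_s=\bigl((\lambda\otimes1)I_S(\omega)\bigr)(s),$$
and this is a period function of $s$.

It remains to see that $I_S$ is parallel. Filter the complexes of absolute forms by the number of differentials coming from $S$. The Gauss--Manin connection is the first connecting homomorphism of this filtration. For each tower $T\to S$, the maps
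$$\Omega^\bullet_T\longrightarrow P(T)\otimes\Omega^\bullet_T\longleftarrow P(S)\otimes\Omega^\bullet_S$$
respect the filtration, and the second is a filtered quasi-isomorphism by Theorem \ref{poincare}. On the right the connecting homomorphism is $d$. Therefore $I_S(\nabla\omega)=(1\otimes d)I_S(\omega)$. This proves 5), and completes the proof of Theorem B. \hfill$\square$

\end{document}
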